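\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,mathtools,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbX}{\mathbb{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\step}[1]{\smallskip\noindent\textit{Step #1.}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Pinched Einstein metrics and branched covers of all degrees]{Pinched Einstein metrics and Gromov--Thurston manifolds of all degrees}
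\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In each dimension $n\geq 4$ we find closed Einstein manifolds with curvature arbitrarily close to $-1$ which are not homotopy equivalent to a locally symmetric space. We also show that over a deep congruence Gromov--Thurston pair, the cyclic branched covers of all degrees carry Einstein metrics, and that none of them is locally symmetric.
\end{abstract}

\maketitle

\section{Introduction}

Up to dimension three, Einstein metrics have constant curvature, and every closed negatively curved manifold carries one. For $n\geq4$, Gromov and Thurston \cite{GT87} found closed manifolds with curvature arbitrarily close to $-1$ and without hyperbolic metric. Their examples are branched covers. By a \emph{Gromov--Thurston pair} $(M,\Sigma)$ we mean a closed oriented hyperbolic $n$-manifold $M$ with a non-empty closed embedded null-homologous totally geodesic submanifold $\Sigma$ of codimension two. A \emph{Gromov--Thurston manifold of degree $d$} is a cyclic $d$-fold cover of $M$ which is totally ramified along $\Sigma$.

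Fine and Premoselli \cite{FP20} produced negatively curved Einstein metrics on some Gromov--Thurston manifolds of dimension four. Hamenst\"adt and J\"ackel \cite[Theorem 1]{HJ24} obtained in every dimension $n\geq 4$ manifolds which are not locally symmetric and which carry both an arbitrarily pinched metric and a negatively curved Einstein metric. We refer to \cite{GH25} for a K\"ahler analogue, to \cite{J25} for related stability results and to \cite{Ham26} for a survey.

In \cite{HJ24} the pinched metric and the Einstein metric are different. Along the branch locus, the curvature of the latter stays a definite distance away from $-1$. Our first result is that a single metric can have both properties.

\begin{theorem}\label{thm:pinched}
Let $n\geq4$ and $\epsilon>0$. There are infinitely many homotopy types of closed $n$-manifolds $X$ with an Einstein metric $g$, $\Ric(g)=-(n-1)g$, such that the following hold.
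\begin{enumerate}
\item The sectional curvature of $g$ lies in $[-1-\epsilon,-1+\epsilon]$.
\item The Weyl tensor $W$ of $g$ satisfies $\int_X|W|^2\,d\vol_g\leq\epsilon$.
\item $X$ is \emph{not} homotopy equivalent to a closed locally symmetric space.
\end{enumerate}
\end{theorem}

The integral in (2) is not divided by the volume. Thus for no $p\in[2,\infty]$ does smallness of $\|W\|_{L^p}$ force a closed negatively curved Einstein manifold to be hyperbolic. In contrast, sufficiently pinched Einstein metrics of positive curvature are round \cite{Ber66}.

The manifolds in Theorem \ref{thm:pinched} come from a variant of the Gromov--Thurston construction. For the branched covers themselves, it is asked in \cite{HJ24} whether all of them admit Einstein metrics. Hamenst\"adt \cite{Ham26} conjectures that they do, uniquely up to scale, and that they are never hyperbolic. The results of \cite{FP20,HJ24} apply to finitely many degrees for each pair, and they need a bound for $\vol(\Sigma)$ by a specific exponential function of the normal injectivity radius. We remove the first restriction and weaken the second to a doubly exponential bound.

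\begin{theorem}\label{thm:all}
For $n\geq4$ there is $c_0=c_0(n)>0$ with the following property. Let $(M,\Sigma)$ be a Gromov--Thurston pair of dimension $n$. Assume that $\Sigma$ has normal injectivity radius at least $R$ and that
\begin{equation}\label{eq:hyp}
\log\big(2+\vol(\Sigma)+\inj(M)^{-1}\big)\leq c_0\,e^{(n-1)R/2}.
\end{equation}
\begin{enumerate}
\item For \emph{every} $d\geq2$, each Gromov--Thurston manifold of degree $d$ over $(M,\Sigma)$ has a metric $g$ of non-constant curvature with $\Ric(g)=-(n-1)g$.
\item If $d\leq e^{(n-1)R/2}$, then $g$ has negative sectional curvature.
\item $M\setminus\Sigma$ has a complete Einstein metric of finite volume.
\end{enumerate}
\end{theorem}

Condition \eqref{eq:hyp} holds eventually along the sequences of pairs in \cite{HJ24}. It also holds eventually along the congruence sequences of \cite[Proposition 1.1]{FP20}, in every dimension. This answers the question in \cite[Section 1.3]{FP20} whether that construction extends beyond dimension four. For the explicit pairs $(M_N,\Sigma_N)$ of level $N$ and their $d$-fold covers $X_{N,d}$ described in Section \ref{sec:congruence} we obtain

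\begin{theorem}\label{thm:congruence}
Let $n\geq4$ and $N\geq N_0(n)$. For every $d\geq2$, the manifold $X_{N,d}$ admits an Einstein metric and is not homotopy equivalent to a closed locally symmetric space.
\end{theorem}

The obstructions to hyperbolicity in \cite{HJ24,Ham26} allow for an exceptional degree. We do not prove the conjecture of \cite{Ham26} in full. We say nothing about uniqueness, and we leave the following open.

\begin{question}
Can \eqref{eq:hyp} be dropped, or replaced by a lower bound for $R$ alone? Do the covers of very large degree admit negatively curved Einstein metrics?
\end{question}

\subsection{Sketch of proof}
As in \cite{FP20,HJ24}, we glue a model Einstein metric into a hyperbolic cone manifold and perturb the result. The model is almost hyperbolic if the cone angle is close to $2\pi$. For Theorem \ref{thm:pinched} we arrange such angles, and arbitrarily large collars, without changing the singular set. To this end we cut a hyperbolic manifold along two almost orthogonal hypersurfaces and double twice. The perturbation argument of \cite{HJ24} then applies.

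Theorem \ref{thm:all} needs a different linear theory, with three parts. On a closed hyperbolic manifold, a heat kernel bound of Bamler \cite{Bam15} gives a $C^0$-estimate which loses only the logarithm of a volume. On the model we prove a Liouville theorem for solutions which do not decay along the branch locus. Finally, as $d\to\infty$ the model develops a long neck, on which the linearized operator almost decouples. For $n=4$ the hyperbolic structure of the surface $\Sigma$ has to be allowed to move in the neck.

To exclude locally symmetric spaces we use an involution with a four-dimensional fixed component. By Mostow rigidity this component would be homotopy equivalent to a locally symmetric space. Our existence results in dimension four and \cite{BCG95} rule this out.

\subsection{Structure of the article}
Section \ref{sec:prelim} collects the analytic and algebraic tools. The cone manifolds and the congruence pairs are built in Section \ref{sec:good}, and the Einstein metrics in Section \ref{sec:einstein}, which ends with the proof of Theorem \ref{thm:all}. Theorems \ref{thm:pinched} and \ref{thm:congruence} are proved in Section \ref{sec:notsym}.

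\section{Preliminaries}\label{sec:prelim}

We put $m=n-2$, $\nu=n-\frac54$ and $\delta=\frac14$. Unless stated otherwise, $C$ and $c$ are positive constants depending only on the dimension. A \emph{tensor} is a symmetric $(0,2)$-tensor field, and a subscript $0$ denotes the trace-free part. We write $\Delta=\tr\nabla^2$, $\xi\odot\xi'=\xi\otimes\xi'+\xi'\otimes\xi$ and $\nabla\odot\xi=\nabla\xi+(\nabla\xi)^t$.

\subsection{The Einstein operator}
This subsection is valid for all $n\geq2$. Given a metric $\bar g$, let $\beta=-\dv_{\bar g}+\frac12d\tr_{\bar g}$ and
\[
\Phi(g)=\Ric(g)+(n-1)g+\tfrac12\,\mathrm{Lie}_{\beta(g)^\sharp}\,g .
\]
Twice the linearization of $\Phi$ at $\bar g$ is the operator
\[
\cL h=-\Delta h+\Ric\circ h+h\circ\Ric-2\mathring Rh+2(n-1)h,
\]
where $\mathring R$ is the usual action of the curvature, with $\mathring R\bar g=\Ric$. If $\Ric=-(n-1)\bar g$, then $\cL=-\Delta-2\mathring R$ and
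\begin{equation}\label{eq:commute}
\tr\cL h=(-\Delta+2(n-1))\tr h,\qquad \dv\cL h=(-\Delta+n-1)\dv h .
\end{equation}
For a hyperbolic metric, $\cL=-\Delta-2$ on trace-free tensors. On a surface of Gauss curvature $-\kappa$, trace-free tensors satisfy the Weitzenb\"ock formula
\begin{equation}\label{eq:surface}
(\Delta+2\kappa)\psi=(\nabla\odot\dv\psi)_0 .
\end{equation}

\begin{lem}[{Detecting Einstein metrics, \cite[Lemma 2.1]{And06}}]\label{lem:detect}
On a closed manifold, a metric $g$ with $\Phi(g)=0$ and $\Ric(g)<0$ satisfies $\Ric(g)=-(n-1)g$.
\end{lem}

Zeros of $\Phi$ which are $C^{2,\alpha}$-close to $\bar g$ are smooth by elliptic regularity. The next lemma goes back to Koiso \cite{Koi78}.

\begin{lem}[$L^2$-spectral gap]\label{lem:koiso}
If $\sec(\bar g)\leq-\kappa\leq0$ and $|\Ric+(n-1)\bar g|\leq\varepsilon$, then $\int\langle\cL h,h\rangle\geq((n-2)\kappa-2\varepsilon)\int|h|^2$ for compactly supported $h$.
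\end{lem}

\begin{proof}
The Bochner formula for $h$ as a vector-valued $1$-form gives $\int|\nabla h|^2\geq\int\langle\mathring Rh-\Ric\circ h,h\rangle$. Hence $\int\langle\cL h,h\rangle\geq-\int\langle\mathring Rh+\Ric\circ h,h\rangle-2\varepsilon\int|h|^2$. In an eigenbasis of $h$, with eigenvalues $h_i$ and sectional curvatures $K_{ij}$, we have
\[
-\langle\mathring Rh+\Ric\circ h,h\rangle=-\sum_{i<j}K_{ij}(h_i+h_j)^2\geq(n-2)\kappa|h|^2 .\qedhere
\]
\end{proof}

All our background metrics have non-positive curvature, and their curvature and its derivatives are bounded in terms of $n$. Fix $\alpha=\frac12$. Let $|h|_j(x)$ be the $C^{j,\alpha}$-norm of the lift $\tilde h$ on the unit ball about a lift $\tilde x$ of $x$ in the universal cover. Interior elliptic estimates give
\begin{equation}\label{eq:interior}
|h|_2(x)\leq C\sup_{B(x,2)}|\cL h|_0+C\|\tilde h\|_{L^2(B(\tilde x,2))}.
\end{equation}
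The last term is at most $C\sup_{B(x,2)}|h|$, and also at most $C(1+\inj^{-n/2})\|h\|_{L^2}$.

\begin{lem}[Perturbation]\label{lem:ift}
Let $\Psi$ be a $C^1$-map between Banach spaces, defined on the $r$-ball about $0$, with $K$-Lipschitz differential. Assume that $D\Psi(0)$ has a linear right inverse $J$ of norm at most $A$, where $A\geq1$. If $A^2\|\Psi(0)\|\leq c(r,K)$, then $\Psi$ has a zero of norm at most $2A\|\Psi(0)\|$.
\end{lem}

\begin{proof}
The map $f\mapsto f-\Psi(Jf)$ is a contraction of the ball of radius $2\|\Psi(0)\|$.
\end{proof}

\subsection{$C^0$-estimates in constant curvature}
The $L^1$-bound in the next lemma is a case of Bamler's estimates for homogeneous bundles \cite{Bam15}. We include a short proof.

\begin{lem}[Heat kernel]\label{lem:heat}
Let $p_s(x,y)$ be the kernel of $e^{-s\cL}$ on $\bbH^l$, and let $\rho=d(x,y)$. Then $\int|p_s(x,y)|\,dy$ is at most $C$ if $l\geq3$, and at most $C(1+s)$ if $l=2$. For $l\geq3$ and $b>0$ we have $\int e^{-b\rho}|p_s(x,y)|\,dy\leq C_be^{-c_bs}$.
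\end{lem}

\begin{proof}
By \eqref{eq:commute} it suffices to treat trace-free tensors. Fix one variable $o$, and use the Hilbert--Schmidt norm of $p=p_s(\cdot,o)$. By symmetry $|p|$ depends only on $\rho$. By Kato's inequality it is at most $Ce^{2s}$ times the scalar heat kernel. This settles $s\leq1$ and justifies the integration below.

Let $e_1,\dots,e_l$ be a parallel frame along a ray from $o$, with $e_1$ radial. Let $A_i$ be the action on tensors of the infinitesimal rotation of the plane $e_1\wedge e_i$. If $h$ is trace-free and $h'$ is its restriction to $e_1^\perp$, then
\[
\sum_{i\geq2}|A_ih|^2=2|h'-h_{11}I|^2+(2l+4)\sum_{i\geq2}h_{1i}^2\geq2|h|^2 .
\]
Equivariance of $p$ under rotations about $o$ means that $\sinh\rho\,\nabla_{e_i}p=\cosh\rho\,A_ip-pA_i$ for $i\geq2$. Therefore $|\nabla p|^2\geq|\nabla|p||^2+(2-Ce^{-\rho})|p|^2$. Since $\partial_sp=\Delta p+2p$, we obtain $(\partial_s-\Delta)|p|\leq Ce^{-\rho}|p|$ weakly. Integration and H\"older's inequality, with $e^{-\rho}\in L^l$, give
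\[
\frac{d}{ds}\|p\|_{L^1}\leq C\|p\|_{L^1}^{1-2/l}\|p\|_{L^2}^{2/l}.
\]
By Lemma \ref{lem:koiso}, $\|p\|_{L^2}\leq Ce^{-(l-2)s}$ for $s\geq1$, and the $L^1$-bounds follow. The last claim follows from H\"older's inequality in the same way, since $e^{-b\rho}\in L^r$ for large $r$.
\end{proof}

\begin{lem}[$C^0$-estimates]\label{lem:C0}
Let $M$ be a closed hyperbolic $l$-manifold, possibly disconnected.
\begin{enumerate}
\item If $l\geq3$, $\omega\geq1$ and $\Lambda\geq\log(2+\omega+\inj(M)^{-1})$, then
\[
\|e^{-s\cL}f\|_\infty\leq C\min\{1,e^{C\Lambda-s}\}\big(\|f\|_\infty+\omega^{-1}\|f\|_{L^2}\big).
\]
In particular $\|\cL^{-1}f\|_\infty\leq C\Lambda(\|f\|_\infty+\omega^{-1}\|f\|_{L^2})$.
\item Let $l=2$, and let $\Pi$ be the orthogonal projection onto the trace-free divergence-free tensors. Then $\|e^{-s\cL}f-\Pi f\|_\infty\leq Ce^{-s}\|f\|_\infty$ for trace-free $f$.
\item On $\bbH^n$ let $u=\cosh d(\cdot,\bbH^{n-2})$. If $|f|_0\leq u^{-\nu}$, then $z=\int_0^\infty e^{-s\cL}f\,ds$ solves $\cL z=f$, and $|z|_2\leq Cu^{-\nu}$.
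\end{enumerate}
\end{lem}

\begin{proof}
(1) Lemma \ref{lem:heat} gives $\|e^{-s\cL}f\|_\infty\leq C\|f\|_\infty$. For $s\geq1$, interior parabolic estimates and Lemma \ref{lem:koiso} give the bound $C(1+\inj(M)^{-l/2})e^{-s}\|f\|_{L^2}$.

(2) By \eqref{eq:commute}, the maximum principle and parabolic regularity, $\dv e^{-s\cL}f$ has $C^1$-norm at most $Ce^{-s}\|f\|_\infty$ for $s\geq2$. By \eqref{eq:surface} this bounds $\partial_se^{-s\cL}f$. Also by \eqref{eq:surface}, $\Pi$ is the projection onto the kernel of $\cL$. Now integrate from $s$ to $\infty$. For $s\leq 2$ use Lemma \ref{lem:heat}.

(3) One computes $-\Delta u^{-\nu}=\nu(\frac14+\frac74u^{-2})u^{-\nu}$. So the mean value $y(\rho)$ of $u^{-\nu}$ over the sphere of radius $\rho$ about $x$ satisfies $(y'\sinh^{n-1}\rho)'\leq-\frac\nu4\,y\sinh^{n-1}\rho$. Hence $y$ is decreasing and $y'\leq-cy$ for $\rho\geq1$, so $y\leq Ce^{-c\rho}u(x)^{-\nu}$. As $|p_s|$ is radial, Lemma \ref{lem:heat} yields $|e^{-s\cL}f|\leq Ce^{-cs}u^{-\nu}$. Now integrate and use \eqref{eq:interior}.
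\end{proof}

\subsection{The approximate Einstein metric of Fine--Premoselli}\label{sec:approx}
We recall \cite[Section 3]{FP20}, keeping track of the cone angle. For $t\in(0,\infty]$ let $u_t$ be the positive root of $(n-1)u^2-(n-3)=2u/t$. It decreases in $t$, with $u_1=1$ and $u_t^2\geq\frac13$. Put
\[
a=u_t^{n-3}(1-u_t^2),\qquad V(u)=u^2-1+au^{3-n}.
\]
Then $V(u_t)=0$, $V'(u_t)=2/t$, and $V>0$ for $u>u_t$. For $t<\infty$, the formula $g_F=V^{-1}du^2+Vd\theta^2$ with $u\geq u_t$ and $\theta\in\bbR/2\pi t\bbZ$ defines a smooth complete metric on a plane $F$. For $t=\infty$ it defines a complete metric on $F=(u_\infty,\infty)\times\bbR$. The \emph{model} is
\begin{equation}\label{eq:model}
\bbX_t=(F\times\bbH^m,\ g_F+u^2g_{\bbH^m}).
\end{equation}
For any function $V$, the curvature operator of \eqref{eq:model} is diagonal in adapted frames. Planes tangent to $F$, mixed planes and planes tangent to $\bbH^m$ have curvature $-\kappa_0,-\kappa_1,-\kappa_2$, where $\kappa_0=V''/2$, $\kappa_1=V'/(2u)$ and $\kappa_2=(1+V)/u^2$. In the model, with $q=au^{1-n}$,
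\begin{equation}\label{eq:kappa}
\kappa_0=1+\tfrac{m(m-1)}2q,\qquad\kappa_1=1-\tfrac{m-1}2q,\qquad\kappa_2=1+q .
\end{equation}
Thus $\bbX_t$ is Einstein with constant $-(n-1)$. For $t\geq1$ we have $q\geq0$. Then $\kappa_0\geq\kappa_2\geq1$, the function $\kappa_0$ is non-increasing in $u$, and $\kappa_1\geq1/t$ is non-decreasing. Fix $t_0=t_0(n)<1$ such that all $\kappa_i\geq\frac12$ for $t\in[t_0,1]$.

A \emph{cone manifold with collar $R$} is a closed connected manifold $X$ with a non-empty closed submanifold $\Sigma$ of codimension two and a hyperbolic metric on $X\setminus\Sigma$, subject to the following condition. The components of $\Sigma$ have disjoint neighborhoods, the \emph{tubes}, whose universal covers carry the metric
\[
dr^2+\sinh^2r\,d\theta^2+\cosh^2r\,g_{\bbH^m},\qquad r<R,\quad\theta\in\bbR/2\pi t\bbZ .
\]
The cone angle $2\pi t$ may depend on the component. We always assume $t\geq t_0$.

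With $u=\cosh r$, the cone metric is \eqref{eq:model} for $V=u^2-1$. Put $U=\cosh R$, and fix a cutoff function $\chi$ which equals $1$ on $[0,\frac14]$ and $0$ on $[\frac12,\infty)$. In each tube, replace $u^2-1$ by $u^2-1+\chi(u/U)au^{3-n}$ and let $u$ range over $[u_t,U)$. This gives a smooth metric $\bar g$ on $X$. The next proposition is read off from the formulas above.

\begin{prop}[The approximate Einstein metric]\label{prop:approx}
For $R\geq R_0(n)$ the following hold, with constants independent of the cone angles.
\begin{enumerate}
\item The curvature of $\bar g$ and each of its derivatives are bounded.
\item $\Phi(\bar g)=\Ric(\bar g)+(n-1)\bar g$ is supported in $\{U/4\leq u\leq U/2\}$, and $|\Phi(\bar g)|_0\leq CU^{1-n}$.
\item In a tube, $\sec(\bar g)\leq-\min\{\frac12,\frac1t\}$ and $|\sec(\bar g)+1|\leq C|a|u^{1-n}$. Planes tangent to $\Sigma$ have curvature $-u_t^{-2}$.
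\item The volume element of a tube is $u^m\,du\,d\theta\,d\vol_\Sigma$.
\item If all cone angles are at most $4\pi$, then $\bar g$ is $C$-bi-Lipschitz equivalent to the cone metric.
\end{enumerate}
\end{prop}

\subsection{Subgroup separability}
We realize $\bbH^n$ by means of the form $\langle x,x\rangle=-\sqrt2x_0^2+x_1^2+\dots+x_n^2$. Let $\Gamma(N)$ be the group of isometries with entries in $\bbZ[\sqrt2]$ which are congruent to the identity modulo $N$. It is a cocompact lattice, and for $N\geq3$ it is torsion free and preserves orientation. If vectors of $\bbZ^{n+1}$ span a positive definite subspace, their common stabilizer acts cocompactly on the subspace of $\bbH^n$ orthogonal to them. Each $\Gamma(N)$ is normalized by
\[
\sigma(x_0,\dots,x_n)=(x_0,\dots,x_4,-x_5,\dots,-x_n).
\]

\begin{thm}[Bergeron--Haglund--Wise \cite{BHW11}]\label{thm:bhw}
Every quasiconvex subgroup $G$ of $\Gamma(3)$ is an intersection of subgroups of finite index.
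\end{thm}

By Scott's criterion \cite{Sco78}, every compact subset of $G\backslash\bbH^n$ therefore embeds in $\Gamma'\backslash\bbH^n$ for some subgroup $\Gamma'\supset G$ of finite index in $\Gamma(3)$.

\section{Good cone manifolds}\label{sec:good}

\begin{definition}
Let $\sigma$ be an isometry of a cone manifold $(X,\Sigma)$ with $\sigma^2=1$. Assume that $\sigma$ acts trivially on the normal disc at each of its fixed points in $\Sigma$. A four-dimensional component $Y$ of its fixed point set which meets $\Sigma$ is called a \emph{slice} of $X$.
\end{definition}

For $n=4$ this just means $Y=X$. In general $\sigma$ is an isometry of $\bar g$, so a slice is totally geodesic and $\pi_1$-injective. It is a four-dimensional cone manifold with singular set $Y\cap\Sigma$, and it inherits its collar and cone angles from $X$.

\subsection{Cone angles close to $2\pi$}
Cone manifolds with angles close to $2\pi$ also appear in \cite{Kap07}, where they come from rotations of large order. The point of the following proposition is that the singular set stays bounded.

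\begin{prop}[Almost smooth cone manifolds]\label{prop:cone}
For $n\geq4$ there are $v_0,i_0>0$, depending only on $n$, and arbitrarily small $\tau>0$ with the following property. For all large $R$ there is a cone manifold $X$ with collar $R$ and with a slice $Y$ such that
\begin{enumerate}
\item every cone angle equals $2\pi(1+\tau)$ or $2\pi(1-\tau)$;
\item the singular sets of $X$ and $Y$ have volume at most $v_0$;
\item in $X$ and in $Y$, loops of length less than $i_0$ are contractible.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Gamma=\Gamma(3)$ and $S=\{x_1=x_2=0\}\subset\bbH^n$. The stabilizer $\Gamma_S$ of $S$ acts on the $(x_1,x_2)$-plane by orthogonal matrices over $\bbZ[\sqrt2]$. These are signed permutation matrices, so the congruence condition makes this action trivial. Put $\Sigma_0=\Gamma_S\backslash S$. Choose $v\in\bbZ e_1+\bbZ e_2$ so that $\tilde H_1=e_1^\perp$ and $\tilde H_2=v^\perp$ meet along $S$ at the angles $\frac\pi2(1\pm\tau)$, with $0<\tau<\min\{\frac12,1-t_0\}$. The number $\tau$ can be made arbitrarily small.

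\step{1} We find a finite cover in which two hypersurfaces meet only in $\Sigma_0$. This is a combination argument of a familiar kind, compare \cite{BC08}.

Given $L>0$, only finitely many double cosets $\Gamma_S\gamma\Gamma_S\neq\Gamma_S$ satisfy $d(S,\gamma S)\leq L$. By Theorem \ref{thm:bhw} some subgroup $\Gamma'\supset\Gamma_S$ of finite index avoids them. Replacing it by $\Gamma'\cap\sigma\Gamma'\sigma$, we may assume that $\sigma$ normalizes it. Let $G_1,G_2$ be the stabilizers of $e_1,v$ in $\Gamma'$. Let $Z$ be obtained by gluing the closed manifolds $H_i=G_i\backslash\tilde H_i$ along their copies of $\Sigma_0$.

The universal cover $\tilde Z$ is a tree of copies of $\bbH^{n-1}$, glued along copies of $S$ which are at least $L$ apart. It has an equivariant developing map to $\bbH^n$. A shortest path in $\tilde Z$ develops to a broken geodesic whose segments, apart from the first and the last, have length at least $L$. At a break, the component of the velocity tangent to $S$ is continuous. So the angle at the break has cosine at most $\cos(\frac\pi2(1-\tau))$, and it is at least $\pi/4$.

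By the local-to-global principle for quasigeodesics, there are universal $L_0$ and $\lambda\in(0,1)$ such that for $L\geq L_0$ the distance between the endpoints of such a broken geodesic is at least $\lambda$ times its length. Take $L=\max\{L_0,4R/\lambda\}$. The developing map is then a bi-Lipschitz embedding. Hence $G=\langle G_1,G_2\rangle\cong\pi_1(Z)$ is quasiconvex, and $Z$ embeds in $G\backslash\bbH^n$. The $R$-neighborhood of $\Sigma_0$ is the product of $\Sigma_0$ with a disc, and it meets $Z$ in the product of $\Sigma_0$ with two diameters.

By Scott's criterion, the closed $R$-neighborhood of $Z$ embeds in $M=\Gamma''\backslash\bbH^n$ for some $\Gamma''\supset G$ of finite index. As $\sigma$ normalizes $G$, we may again assume that it normalizes $\Gamma''$.

\step{2} Cut $M$ along $H_1\cup H_2$. The result $M_{\rm cut}$, possibly disconnected, has four corners. Each is a copy of $\Sigma_0$ along which a face from $H_1$ meets a face from $H_2$ at the angle $\frac\pi2(1\pm\tau)$. Double $M_{\rm cut}$ along the faces from $H_1$, and double the result along its boundary. Each corner gives a component of the singular set with cone angle $2\pi(1\pm\tau)$ and collar $R$. Let $X$ be a component of the double which contains one of them.

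The map $\sigma$ preserves $H_1$ and $H_2$, and near $\Sigma_0$ it acts trivially on the disc factor. So it acts on each of the four copies of $M_{\rm cut}$, and it preserves each tube, hence $X$. The image of $S\cap\{x_5=\dots=x_n=0\}$ in a singular component lies in a slice $Y$. The volumes in (2) are at most four times those of $\Sigma_0$ and of the two-dimensional part of the fixed point set of $\sigma$ in $\Sigma_0$. These depend only on $n$.

\step{3} Let $i_0=\min\{1,\inj(\Gamma\backslash\bbH^n)\}$, and consider a loop in $X$ of length less than $i_0$. If it comes within $R-1$ of the singular set, it lies in a tube. It is then homotopic to its projection to $\Sigma_0$, which is not longer and hence contractible. Otherwise, its image in $M$ lies in an embedded $i_0$-ball at distance at least $R-2$ from $\Sigma_0$. If $\lambda(R-2)>2$, this ball meets at most one sheet of $Z$. So the loop lies in a ball, or in the double of a convex set along a face, and is contractible. The claim for $Y$ follows from $\pi_1$-injectivity.
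\end{proof}

\subsection{Congruence pairs}\label{sec:congruence}
The following pairs are essentially those of \cite{GT87} and \cite[Section 2]{FP20}. Let $N\geq3$, $i,j\in\{1,2\}$, $v\in\Gamma(N)e_i$ and $v'\in\Gamma(N)e_j$. Then $\langle v,v'\rangle-\delta_{ij}$ lies in $N\bbZ[\sqrt2]$. Its Galois conjugate has absolute value at most $2$, because the conjugate form is positive definite. Taking norms, we find that
\[
\langle v,v'\rangle=\delta_{ij}\qquad\text{or}\qquad|\langle v,v'\rangle|\geq N^2/2-1 .
\]
If $\langle v,v'\rangle=1$, then $v=v'$, again by definiteness. So for $v\neq v'$, the hyperplanes $v^\perp$ and $v'^\perp$ are either orthogonal, with $i\neq j$, or at distance at least $2\log N-2$. The two orbits therefore define embedded cooriented hypersurfaces in $\Gamma(N)\backslash\bbH^n$ which meet orthogonally.

Let $M_N$ be the cover of degree at most two given by the mod $2$ intersection number with the second hypersurface. Let $H_1,H_2\subset M_N$ be the preimages of the hypersurfaces. Then $H_2$ bounds a region $M^+$, and $\Sigma_N=H_1\cap H_2$ bounds $H_1^+=H_1\cap M^+$. Let $X_{N,d}$ be obtained by cutting $M_N$ along $H_1^+$ and gluing $d$ copies cyclically.

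\begin{prop}[Congruence pairs]\label{prop:congruence}
For $N\geq N_0(n)$ the pair $(M_N,\Sigma_N)$ satisfies \eqref{eq:hyp} with $R=\log N-1$. Moreover, each $X_{N,d}$ has a slice which is a Gromov--Thurston manifold of degree $d$ over a four-dimensional pair satisfying \eqref{eq:hyp}.
\end{prop}

\begin{proof}
The normal injectivity radius is at least $\log N-1$ by the above. We have $\inj(M_N)\geq c$, since $\Gamma(1)$ is cocompact. Also $\vol(\Sigma_N)\leq C\vol(M_N)\leq CN^{2(n+1)^2}$. This gives \eqref{eq:hyp} for large $N$.

The map $\sigma$ preserves both orbits $\Gamma(N)e_i$. So it acts on $M_N$ and preserves $H_1$ and $H_2$ with their coorientations. It has a fixed point on $\Sigma_N$, so it preserves $M^+$. Hence it acts on $X_{N,d}$ sheet by sheet, and its fixed point set there is the preimage of its fixed point set in $M_N$.

Let $M'\subset M_N$ be the fixed component covered by $\bbH^4=\{x_5=\dots=x_n=0\}$. It is oriented, by the congruence condition. It is orthogonal to $H_1$ and $H_2$, so $\Sigma_N\cap M'$ bounds $H_1^+\cap M'$. The preimage of $M'$ is a slice of the required form. The group $\pi_1(M')$ contains a subgroup of index at most two of the group $\Gamma(N)$ for $n=4$. Thus the bounds above also hold for $(M',\Sigma_N\cap M')$.
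\end{proof}

\section{Construction of the Einstein metrics}\label{sec:einstein}

\subsection{Singular sets of bounded volume}
Here we follow \cite[Section 4]{HJ24}.

\begin{prop}\label{prop:bounded}
Fix $v_0,i_0>0$. Consider cone manifolds $(X,\Sigma)$ of dimension $n\geq4$ with collar $R$, cone angles at most $4\pi$, $\vol(\Sigma)\leq v_0$, and no essential loop shorter than $i_0$. For large $R$ there is a metric $g$ with $\Ric(g)=-(n-1)g$, and $g-\bar g\to0$ in $C^{2,\alpha}$ and in $H^2$ as $R\to\infty$.
\end{prop}

\begin{proof}
In this proof constants may depend on $v_0$ and $i_0$. By Proposition \ref{prop:approx} and Lemma \ref{lem:koiso}, $\cL$ is invertible and $\|h\|_{H^2}\leq C\|\cL h\|_{L^2}$. As $\inj(\bar g)\geq c$, the estimate \eqref{eq:interior} bounds $\cL^{-1}$ from $C^{0,\alpha}\cap L^2$ to $C^{2,\alpha}\cap H^2$. In these norms $D\Phi$ is uniformly Lipschitz near $\bar g$, since in a product one factor can be estimated in $C^{0,\alpha}$. The tubes have volume at most $CU^{n-1}$, so $\Phi(\bar g)$ has norm at most $CU^{(1-n)/2}$. Apply Lemmas \ref{lem:ift} and \ref{lem:detect}.
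\end{proof}

\subsection{A Liouville theorem for the model}\label{sec:liouville}
Let $d\in\{2,3,\dots,\infty\}$. A tensor on $\bbX_d$ is \emph{periodic} if it is invariant under $\theta\mapsto\theta+2\pi$. Put
\[
\eta=du/u,\qquad w=\min\{V'(u),1\}.
\]
Then $|\eta|^2=V/u^2=\kappa_2-u^{-2}$. The Hessian of $u$ on $F$ is $u\kappa_1g_F$. From $V''=2\kappa_0\geq2$, $(V'^2)'=4\kappa_0V'$ and the monotonicity of $\kappa_0$ we get
\begin{equation}\label{eq:V}
V\geq(u-u_d)^2,\qquad V'^2\geq4\kappa_0V .
\end{equation}
In particular $|dw|^2\leq\kappa_0w^2$. Note also that $w=1$ for $u\geq\frac32$.

Let $D$ be the projection of $\nabla$ to the summands of $TF\oplus T\bbH^m$. We use orthonormal frames $e_a$ and $e_i$ of the two summands, and we identify the second isometrically with the tangent bundle of $\bbH^m$. Then $\nabla_{e_a}=D_{e_a}$ and $\nabla_{e_i}=D_{e_i}+A_i$, where $A_ie_a=\eta_ae_i$ and $A_ie_j=-\delta_{ij}\eta^\sharp$. Let $\Delta_F$ and $\Delta_\Sigma$ be the $D$-Laplacians for $g_F$ and $g_{\bbH^m}$. Then
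\begin{equation}\label{eq:laplace}
\Delta=\Delta_F+mD_\eta+u^{-2}\Delta_\Sigma+\sum_i(2A_i\nabla_{e_i}-A_i^2).
\end{equation}
Write a tensor as $h=(P,B,T)$ with $P=(h_{ab})$, $B=(h_{aj})$ and $T=(h_{jk})$. Summing over repeated indices, we have
\begin{equation}\label{eq:A}
\begin{gathered}
(A_ih)_{ab}=-\eta_aB_{bi}-\eta_bB_{ai},\qquad(A_ih)_{aj}=-\eta_aT_{ij}+\delta_{ij}P_{ab}\eta_b,\\
(A_ih)_{jk}=\delta_{ij}\eta_aB_{ak}+\delta_{ik}\eta_aB_{aj},\\
\mathring Rh=\big(\kappa_0P-(\kappa_0\tr P+\kappa_1\tr T)g_F,\ \ \kappa_1B,\ \ \kappa_2T-(\kappa_2\tr T+\kappa_1\tr P)I\big).
\end{gathered}
\end{equation}

For periodic $\xi$ let $[\xi]^2$ be the mean of $|\xi|^2$ over $\theta\in[0,2\pi]$. Along the $\theta$-curves the polar frame of $F$ rotates with speed $V'/2$. So Fourier expansion and \eqref{eq:V} show that, where $w\leq\frac12$,
\begin{equation}\label{eq:angular}
[D_{e_\theta}\xi]^2\geq
\begin{cases}
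\kappa_0[\xi]^2&\text{for $1$-forms on $F$},\\
4\kappa_0[\xi]^2&\text{for trace-free tensors on $F$},\\
V^{-1}[\xi]^2&\text{for functions of mean zero in $\theta$}.
\end{cases}
\end{equation}
Here $e_\theta=V^{-1/2}\partial_\theta$.

\begin{prop}[Liouville theorem]\label{prop:liouville}
A periodic tensor $h$ on $\bbX_d$ with $\cL h=0$ and $|h|=O(u^{-\nu}w^{-\delta})$ vanishes.
\end{prop}

No decay along $\bbH^m$ is assumed, so Lemma \ref{lem:koiso} does not apply. We use instead that the equation is triangular on trace-free divergence-free tensors. Decouplings of this kind are familiar from the study of black hole stability, see \cite{GH02}.

\begin{proof}
By interior estimates, all derivatives of $h$ obey the same bound as $h$. In this proof $\int$ denotes integration with respect to $du\,d\theta$ over $F$ modulo $\theta\mapsto\theta+2\pi$, at a fixed point of $\bbH^m$. All integrands below are $O(u^{m+2-2\nu}w^{-2\delta})$, hence $O(u^{-3/2}w^{-1/2})$. For $d=\infty$, both $w$ and $\sqrt V$ are comparable to $u-u_\infty$ near $u_\infty$. So the integrals are bounded functions on $\bbH^m$, and integration by parts produces no boundary terms. We repeatedly use a consequence of the Omori--Yau maximum principle:
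\begin{equation}\label{eq:max}
\text{a bounded function $y\geq0$ on $\bbH^m$ with $\Delta_\Sigma y\geq cy$ vanishes.}
\end{equation}

\step{1: $\tr h=0$ and $\dv h=0$} Let $\xi$ be $\tr h$ or $\dv h$. By \eqref{eq:commute}, $\Delta|\xi|^2\geq2(n-1)|\xi|^2$. Integrate against $u^m$ and apply \eqref{eq:max} to $y=\int u^{m-2}|\xi|^2$.

\step{2: $P=0$} From now on $\dv$ is the divergence on $F$. By Step 1, $\tr T=-\tr P$ and $\sum_i(\nabla_{e_i}h)_{ia}=-(\dv P)_a$. By \eqref{eq:A}, the $P$-block of the sum in \eqref{eq:laplace} is therefore
\[
2\eta\odot\dv P+m\,\eta\odot P\eta+2(\tr P)\,\eta\otimes\eta .
\]
Put $\hat P=u^{m/2}P$ and
\[
\mu=u^{-m/2}\Delta_Fu^{m/2}=m\kappa_1+\tfrac{m(m-2)}4|\eta|^2\geq2\kappa_1 .
\]
The $P$-block of $\Delta h+2\mathring Rh=0$ becomes
\[
-u^{-2}\Delta_\Sigma\hat P=(\Delta_F+2\kappa_0-\mu)\hat P+2\eta\odot\dv\hat P+2(\tr\hat P)\big(\eta\otimes\eta-(\kappa_0-\kappa_1)g_F\big).
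\]
Write $\hat P=\psi+u^{-1}\phi\,g_F$ with $\psi$ trace-free. Using \eqref{eq:surface}, the two parts of this equation are
\begin{align*}
-\Delta_\Sigma\psi&=\big(D\odot(u^2\dv\psi)\big)_0-\mu u^2\psi+2(du\odot d\phi)_0,\\
-u^{-2}\Delta_\Sigma\phi&=\Delta_F\phi-\mu'\phi+2\langle du,\dv\psi\rangle,
\end{align*}
where $\mu'=\mu-2\kappa_1+2\kappa_0-2|\eta|^2\geq2u^{-2}$ and differentials are taken along $F$. Pair the first equation with $\psi$ and the second with $2\phi$. The Hessian of $u$ on $F$ is pure trace, so $\int\psi(du,d\phi)=-\int\phi\langle du,\dv\psi\rangle$. Hence the mixed terms cancel, and
\begin{equation}\label{eq:P}
\int\langle\Delta_\Sigma\hat P,\hat P\rangle=\int\Big(2u^2|\dv\psi|^2+\mu u^2|\psi|^2+2|d\phi|^2+2\mu'\phi^2\Big).
\end{equation}
We have $\mu\geq c$ where $w\geq\frac14$. For $\psi_1=\chi(w)\psi$, \eqref{eq:surface} and \eqref{eq:angular} give
\[
2\int|\dv\psi_1|^2=\int\big(|D^F\psi_1|^2-2\kappa_0|\psi_1|^2\big)\geq2\int|\psi_1|^2,
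\]
where $D^F$ is the derivative along $F$. So \eqref{eq:P} is at least $c\int|\hat P|^2$, and \eqref{eq:max} applies to $y=\int|\hat P|^2$.

\step{3: $B=0$} Now $\tr T=0$ and $\sum_i(\nabla_{e_i}h)_{ij}=-(\dv B)_j$. We regard $B$ as a $1$-form on $F$ with values in $T^*\bbH^m$. By \eqref{eq:A}, the $B$-block of the sum in \eqref{eq:laplace} is $2\eta\otimes\dv B+m\,\eta\otimes B(\eta)-|\eta|^2B$. For $\hat B=u^{m/2}B$ we obtain
\[
-u^{-2}\Delta_\Sigma\hat B=(\Delta_F-\mu+2\kappa_1-|\eta|^2)\hat B+2\eta\otimes\dv\hat B .
\]
Pair with $u^2\hat B$ and put $b=u\hat B$. This gives
\[
\int\langle\Delta_\Sigma\hat B,\hat B\rangle=\int\Big(|D^Fb|^2-2\langle b(\eta),\dv b\rangle+2|b(\eta)|^2+(\mu-2\kappa_1)|b|^2\Big).
\]
By Bochner's formula, $\int|D^Fb|^2\geq\int(|\dv b|^2+\kappa_0|b|^2)$. So the right hand side is at least $\int|b|^2\geq\frac13\int|\hat B|^2$, and \eqref{eq:max} applies.

\step{4: $T=0$} The $T$-block of the sum in \eqref{eq:laplace} is now $-2|\eta|^2T$. Since $\kappa_2-|\eta|^2=u^{-2}$, the equation reads
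\begin{equation}\label{eq:T}
(\cD+\cL_\Sigma)T=0,\qquad\text{where}\quad\cD=-u^2(\Delta_F+mD_\eta),\quad\cL_\Sigma=-\Delta_\Sigma-2 .
\end{equation}
The operator $\cD$ acts on $L^2(u^{m-2}du\,d\theta)$, with quadratic form $\int u^m|d\phi|^2$. We have $\int_{u_d}^us^{m-2}ds\leq u^{m-2}(u-u_d)$. Integration by parts and \eqref{eq:V} thus give the Hardy inequality
\[
\int u^{m-2}\phi^2\leq4\int u^{m-2}(u-u_d)^2(\partial_u\phi)^2\leq12\int u^m|d\phi|^2 .
\]
So $\cD\geq\frac1{12}$. View $T$ as a bounded tensor on $\bbH^m$ with coefficients in this Hilbert space. By \eqref{eq:T}, $T=e^{-s\cD}e^{-s\cL_\Sigma}T$ for all $s$. By Lemma \ref{lem:heat} the right hand side is $O((1+s)e^{-s/12})$. Hence $T=0$.
\end{proof}

\subsection{The neck}
Let $X$ be a Gromov--Thurston manifold of degree $d$ over $(M,\Sigma)$. It is a cone manifold with collar $R$ and cone angle $2\pi d$, and we equip it with $\bar g$. For the rest of Section \ref{sec:einstein}, \emph{all tensors on $X$ are invariant under the deck group}. In the tubes they are then periodic. Outside the tubes we set $w=1$ and $u=U$. Put
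\[
\|h\|_{j,\gamma}=\sup_Xw^{-\gamma}|h|_j,\qquad\omega=\big(1+U^{n-1}\vol(\Sigma)\big)^{1/2},\qquad\Lambda=\log\big(2+\omega+\inj(M)^{-1}\big).
\]
For $n=4$ let $\cH$ be the space of trace-free divergence-free tensors on $\Sigma$, with the sup norm. By ellipticity this norm controls all derivatives. For $n\geq5$ let $\cH=0$. For $k\in\cH$, the tensor $u^2k$ on the tubes has blocks $(0,0,k)$.

A tensor in a tube splits into five parts: the trace and trace-free parts of $P$, the block $B$, and the trace and trace-free parts of $T$. Let $\mathcal P$ multiply them by $2\kappa_0$, $-2\kappa_0$, $0$, $2\kappa_0$ and $-2u^{-2}$, respectively, and put
\[
\cL'=-(\Delta_F+mD_\eta+u^{-2}\Delta_\Sigma)+\mathcal P .
\]
Where $w<1$, the quantities $\eta$ and $\kappa_1$ and their derivatives are $O(w)$. Moreover $(m-1)\kappa_2=\kappa_0+(m-2)\kappa_1$. So \eqref{eq:laplace} and \eqref{eq:A} show that in this region
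\begin{equation}\label{eq:coupling}
|(\cL-\cL')h|_0\leq Cw\,|h|_2 .
\end{equation}

\begin{lem}[Estimates in the neck]\label{lem:neck}
There is $w_0=w_0(n)\in(0,\frac12)$ such that, with $\zeta=\chi(w/w_0)$, the following hold for all $d$ and all $h$ supported in $\{w<w_0\}$.
\begin{enumerate}
\item $\|h\|_{2,-\delta}\leq C\|\cL h\|_{0,-\delta}$.
\item If $n\geq5$ and $\cL'h=f_1+f_2$, then $\|h\|_{2,0}\leq C(\Lambda\|f_1\|_{0,0}+\|f_2\|_{0,\delta})$.
\item If $n=4$, there is $k\in\cH$, linear in $h$, with $\|k\|_\infty+\|h-\zeta u^2k\|_{2,\delta}\leq C\|\cL'h\|_{0,\delta}$.
\end{enumerate}
\end{lem}

\begin{proof}
We prove (1) for $\cL'$, with a constant independent of $w_0$. By \eqref{eq:coupling} this suffices if $w_0$ is small. The estimate \eqref{eq:interior} also holds for $\cL'$. Near the neck, a $\theta$-arc of parameter length $2\pi$ has bounded length, so $[h]$ controls the local $L^2$-norms in \eqref{eq:interior}. Hence it is enough to prove the weighted bounds for $[h]$, and in case (3) for $k$ and $[h-u^2k]$ on $\{w\leq w_0\}$.

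By \eqref{eq:V}, $\Delta w=V'V''+O(V)=2\kappa_0w+O(w^2)$ and $|dw|^2\leq\kappa_0w^2$. For small $w_0$ it follows that on $\{w\leq w_0\}$
\begin{equation}\label{eq:barrier}
\Delta w^{-\delta}\leq-\tfrac18\kappa_0w^{-\delta},\qquad\tfrac18\kappa_0w^\delta\leq\Delta w^\delta\leq\tfrac34\kappa_0w^\delta .
\end{equation}
Write $h=h^\circ+h^\perp$, where $h^\circ$ is the mean over $\theta$ of the trace-free part of $T$. The operator $\cL'$ respects this splitting.

\step{1} By \eqref{eq:angular}, the mean over $\theta$ of $|D_{e_\theta}h^\perp|^2+\langle\mathcal Ph^\perp,h^\perp\rangle$ is at least $\kappa_0[h^\perp]^2$. Kato's inequality in the remaining directions shows that $y=[h^\perp]$ satisfies $\Delta y\geq\kappa_0y-[\cL'h]$ where $y>0$. Let $\gamma\in\{0,\pm\delta\}$. At a positive maximum of $w^{-\gamma}y$ we have $\Delta y\leq\frac34\kappa_0y$ by \eqref{eq:barrier}. Therefore
\[
\sup w^{-\gamma}[h^\perp]\leq4\sup w^{-\gamma}|\cL'h| .
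\]
This is the required bound for $h^\perp$ in all three cases.

\step{2} The part $h^\circ$ is a radial function on the disc $F_0=\{w\leq w_0\}\subset F$, with values in the trace-free tensors on the closed manifold $\Sigma$. It vanishes on $\partial F_0$. With $f^\circ=u^2\cL'h^\circ=(\cD+\cL_\Sigma)h^\circ$ we have
\begin{equation}\label{eq:rep}
h^\circ=\int_0^\infty e^{-s\cD}e^{-s\cL_\Sigma}f^\circ\,ds ,
\end{equation}
where $e^{-s\cD}$ is now the Dirichlet heat semigroup of $F_0$. It preserves positivity, and $\cD=-u^2\Delta$ on functions on $F$. The maximum principle, with \eqref{eq:barrier} and the barriers $1$, $w^{-\delta}$ and $w_0^\delta-w^\delta$, gives
\[
e^{-s\cD}1\leq1,\qquad e^{-s\cD}w^{-\delta}\leq e^{-s/24}w^{-\delta},\qquad\int_0^\infty e^{-s\cD}w^\delta\,ds\leq24 .
\]
The second bound and Lemma \ref{lem:heat} prove (1). In (2) we have $m\geq3$. The contribution of $f_2$ to \eqref{eq:rep} is controlled by the third bound and Lemma \ref{lem:heat}. The contribution of $f_1$ is controlled by the first bound and Lemma \ref{lem:C0}(1), since $\vol(\Sigma)\leq\omega^2$ and $\inj(\Sigma)\geq\inj(M)$.

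\step{3} Let $n=4$ and $\|\cL'h\|_{0,\delta}=1$. Here $u^2\kappa_0=1+V$. For small $w_0$, \eqref{eq:barrier} therefore gives $e^{-s\cD}w^\delta\leq e^{4s/5}w^\delta$. By Lemma \ref{lem:C0}(2) and \eqref{eq:rep}, $|h^\circ-\Pi h^\circ|\leq Cw^\delta$.

The remaining part $z=\Pi h^\circ$ satisfies $|\cD z|=|\Pi f^\circ|\leq Cw^\delta$, so $|z|\leq C$ by the third bound above. Let $k\in\cH$ be its value at the center of $F_0$. For radial functions, $u^mV\partial_uz=-\int_{u_d}^us^{m-2}\cD z\,ds$. Comparison with the same formula for $w^\delta$ gives $|\partial_uz|\leq C\partial_uw^\delta$. Hence $|z-k|\leq Cw^\delta$, which proves (3).
\end{proof}

\subsection{Invertibility of the linearized Einstein operator}
We take integral norms on $X$ with respect to $d^{-1}d\vol_{\bar g}$. The tubes then have volume at most $C\omega^2$. Let $\gamma=\delta$ if $n=4$ and $\gamma=0$ if $n\geq5$. Define
\[
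\|f\|_0=\|f\|_{0,\gamma}+\omega^{-1}\|f\|_{L^2},\qquad\|h\|_2=\|h\|_{2,\gamma}+\omega^{-1}\|h\|_{H^2}.
\]
These are weighted versions of the hybrid norms of \cite{HJ24}.

\begin{prop}[$\cL$ is invertible, uniformly in $d$]\label{prop:invertible}
There is $\varepsilon_0=\varepsilon_0(n)>0$ such that the following holds for all $d\geq2$ if $\Lambda\leq\varepsilon_0U^\nu$. Every $f\in C^{0,\alpha}$ can be written as $f=\cL(\zeta u^2k+h')$, where $k\in\cH$ and $h'\in C^{2,\alpha}$ depend linearly on $f$ and
\[
\|k\|_\infty+\|h'\|_2\leq C\Lambda\|f\|_0 .
\]
\end{prop}

\begin{proof}
Let $h\in C^{2,\alpha}$, and put $f=\cL h$ and $K=\|h\|_{2,-\delta}$.

\step{1} We show that
\begin{equation}\label{eq:outer}
\begin{aligned}
|h|&\leq C\big(\Lambda\|f\|_0+(u^{-\nu}+\Lambda U^{-\nu})K\big)\quad\text{on }\{u\geq3\},\\
\omega^{-1}\|h\|_{H^2}&\leq C(\|f\|_0+K).
\end{aligned}
\end{equation}
Let $\zeta_1$ be a cutoff function of $u$ which is $0$ for $u\leq2$ and $1$ for $u\geq3$. The tensor $\zeta_1h$ descends to $M$. On $\{u\geq2\}$, the metric $\bar g$ and the hyperbolic metric are uniformly comparable. They differ by $O(u^{1-n})$ with all derivatives, and they agree for $u\geq U/2$. So the operator $\cL_M$ of the hyperbolic metric satisfies
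\[
\cL_M(\zeta_1h)=\zeta_1f+e,\qquad|e|_0\leq CKu^{1-n},
\]
with $e$ supported in $\{2\leq u\leq U/2\}$. Lemma \ref{lem:koiso} on $M$ and the volume bound for the tubes now give the $H^2$-estimate.

For each tube in $M$, lift $e$ to the $R$-neighborhood of $\bbH^{n-2}$ in $\bbH^n$ and extend it by zero. Lemma \ref{lem:C0}(3) provides a solution of $\cL z=e$ with $|z|_2\leq CKu^{-\nu}$. It is invariant under the fundamental group of the tube. The tensors $\chi(u/(2U))z$ of the various tubes define a tensor $z'$ on $M$, and
\[
\cL_M(\zeta_1h-z')=\zeta_1f+e',
\]
where $e'$ is supported in the closed tubes and $|e'|\leq CKU^{-\nu}$. By Lemma \ref{lem:C0}(1), $|\zeta_1h-z'|\leq C\Lambda(\|f\|_0+KU^{-\nu})$. This proves \eqref{eq:outer}.

\step{2} We show that $K\leq C\Lambda\|f\|_0$ if $\varepsilon_0$ is small. Apply Lemma \ref{lem:neck}(1) to $\zeta h$, and use \eqref{eq:interior} elsewhere. This gives
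\[
K\leq C\Big(\|f\|_0+\sup_{\{w\geq c\}}|h|\Big).
\]
Suppose the claim fails. Then there is a sequence of manifolds $X_j$, of degrees $d_j$, and of tensors $h_j$ with $K_j=1$, $\Lambda_j\|f_j\|_0\to0$ and $\Lambda_jU_j^{-\nu}\to0$. In particular $U_j\to\infty$. There are points $x_j$ with $w(x_j)\geq c$ and $|h_j(x_j)|\geq c$. By \eqref{eq:outer}, $u(x_j)$ is bounded.

Lift $h_j$ to the universal cover $\{u<U_j\}\subset\bbX_{d_j}$ of the tube containing $x_j$. After an isometry, $x_j$ has $\theta=0$ and lies over a fixed point of $\bbH^m$. Pass to a subsequence along which $d_j$ tends to some $d\in\{2,3,\dots,\infty\}$. If $d=\infty$, the metrics converge smoothly to that of $\bbX_\infty$ on compact sets, in the coordinates $(u,\theta)$. The points $x_j$ stay in such a set because $w(x_j)\geq c$. In all cases a subsequence of the $h_j$ converges to a non-zero periodic solution of $\cL h=0$ on $\bbX_d$. By $K_j=1$ and \eqref{eq:outer}, the limit is $O(u^{-\nu}w^{-\delta})$. This contradicts Proposition \ref{prop:liouville}.

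\step{3} By Step 2, $\cL$ is injective on invariant tensors. Being elliptic and self-adjoint, it is invertible on them. By \eqref{eq:coupling} and $1-\delta\geq\delta$,
\[
\cL'(\zeta h)=\zeta f+f_2,\qquad\|f_2\|_{0,\delta}\leq CK\leq C\Lambda\|f\|_0 .
\]
Apply part (2) or (3) of Lemma \ref{lem:neck} to $\zeta h$, and put $h'=h-\zeta u^2k$, with $k=0$ if $n\geq5$. The H\"older norm of $(1-\zeta)h$ is at most $CK$, and the $H^2$-norm of $h'$ is controlled by \eqref{eq:outer} and $\|k\|_\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:all}}
For $n=4$ the term $\zeta u^2k$ does not decay in the neck. We absorb it in a change of the hyperbolic metric $g_\Sigma$, much as the trivial Einstein variations are treated in \cite{Bam12}.

Let $k\in\cH$ be small. Consider the equation for a function $\phi$ which says that
\[
g_k=(1+\phi)g_\Sigma+k
\]
has curvature $-1$; compare \cite{Wol89}. At $(k,\phi)=0$ its linearization in $k$ vanishes, and its linearization in $\phi$ is $1-\frac12\Delta$. By the maximum principle this operator has a uniformly bounded inverse from $C^{2,\alpha}$ to $C^{4,\alpha}$. So on a ball of uniform size in $\cH$ there is a smooth solution $k\mapsto\phi(k)\in C^{4,\alpha}$, with uniformly bounded derivatives, $\phi(0)=0$ and $D\phi(0)=0$. Put
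\[
\bar g_k=\bar g+\zeta u^2(g_k-g_\Sigma),\qquad\Psi(k,h)=2\Phi(\bar g_k+h).
\]
Here $\Phi$ is always taken relative to $\bar g$. For $n\geq5$ we have $k=0$ and $\bar g_k=\bar g$.

We claim that $D\Psi$ is uniformly Lipschitz on a ball of uniform size, for the norms $\|k\|_\infty+\|h\|_2$ and $\|\cdot\|_0$. Where $\zeta=1$, the metric $\bar g_k=g_F+u^2g_k$ is locally isometric to the model, hence Einstein. By \eqref{eq:A} it satisfies $\beta(\bar g_k)=2\phi\eta$ there. Thus $\Psi(k,0)-\Psi(0,0)$ is supported in the neck and is $O(w)$ in the local H\"older norms, and so are its derivatives in $k$. The remainder $\Psi(k,h)-\Psi(k,0)$ is a linear combination of $h$, $\nabla h$ and $\nabla^2h$ whose coefficients are smooth functions of the $2$-jets of $\bar g_k$ and $h$. Multiplication by a coefficient which is bounded in $C^{0,\alpha}$ is bounded for $\|\cdot\|_0$. This proves the claim.

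We have $D\Psi(0)(k,h)=\cL(\zeta u^2k+h)$, and $\|\Psi(0)\|_0\leq CU^{1-n}$ by Proposition \ref{prop:approx}. Condition \eqref{eq:hyp} forces $R\to\infty$ as $c_0\to0$, and it gives $\Lambda\leq C(R+c_0e^{(n-1)R/2})$. So $\varepsilon=\Lambda U^{(1-n)/2}$ is as small as we wish if $c_0$ is small. Then Proposition \ref{prop:invertible} applies, and so does Lemma \ref{lem:ift} with $A=C\Lambda$. We obtain an invariant zero $g$ of $\Phi$ with
\begin{equation}\label{eq:close}
\sup_X|g-\bar g|_2\leq C\Lambda U^{1-n}\leq C\varepsilon\,e^{-(n-1)R/2}.
\end{equation}
It is Einstein by Lemma \ref{lem:detect}. By Proposition \ref{prop:approx}(3), $\sec(\bar g)\leq-1/d$, and some planes have curvature $-u_d^{-2}\leq-u_2^{-2}<-1$. With \eqref{eq:close} this proves (1) and (2).

For (3), push the metrics down to $M\setminus\Sigma$ and let $d\to\infty$. In the coordinates $(u,\theta)$, the metrics $\bar g$ converge on compact sets to the metric glued from $\bbX_\infty$ modulo $\theta\mapsto\theta+2\pi$. This metric has finite volume, and it is complete because $V$ has a double zero at $u_\infty$. By \eqref{eq:close} and elliptic regularity, a subsequence of the metrics $g$ converges to an Einstein metric which is bi-Lipschitz equivalent to it. \qed

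\section{Einstein manifolds not homotopy equivalent to locally symmetric spaces}\label{sec:notsym}

In dimension four the following lemma is due to Besson, Courtois and Gallot \cite{BCG95}. Their argument extends to pinched metrics in all even dimensions.

\begin{lem}[Rigidity]\label{lem:rigid}
Let $n\geq4$ be even. Let $(Y,g)$ be a closed $n$-manifold with $\Ric(g)=-(n-1)g$ which is homotopy equivalent to a closed hyperbolic manifold $Y_0$. If $n=4$, or if $|W|\leq c(n)$, then $g$ is hyperbolic.
\end{lem}

\begin{proof}
We may assume that $Y$ is oriented. The volume entropy of $g$ is at most $n-1$ by Bishop's inequality. So the entropy--volume inequality of \cite{BCG95} gives $\vol(Y)\geq\vol(Y_0)$.

The curvature tensor of $g$ is the sum of $W$ and the tensor of constant curvature $-1$. Expand the Pfaffian in powers of $W$. As $W$ is totally trace-free, the linear term vanishes, and the ratio of the quadratic term to the constant term is $c_n|W|^2$ with $c_n>0$. The Gauss--Bonnet formula gives
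\[
\vol(Y_0)=\int_Y\big(1+c_n|W|^2+O(|W|^3)\big)\,d\vol_g,
\]
with no error term for $n=4$. Hence $W=0$.
\end{proof}

Fixed point sets of the isometries supplied by Mostow rigidity are also the main tool in \cite{GT87} and \cite[Section 5]{HJ24}. We use them to reduce to dimension four.

\begin{prop}\label{prop:notsym}
Let $X$ be a cone manifold with collar $R\geq R_0$. Assume that a slice $Y$ of $X$ carries a metric $g$ of non-constant curvature with $\Ric(g)=-3g$. Then $X$ is not homotopy equivalent to a closed locally symmetric space.
\end{prop}

\begin{proof}
Suppose that $X$ is homotopy equivalent to a closed locally symmetric space $X_0$. Since $\bar g$ is negatively curved, $X$ is aspherical and $G=\pi_1(X)$ is word hyperbolic. So the universal cover $\tilde X_0$ is contractible and contains no flat plane. It is therefore a negatively curved symmetric space of dimension $n$.

Lift the involution defining $Y$ to an isometry $\tilde\sigma$ of $(\tilde X,\bar g)$ which fixes a lift of $Y$. By Mostow rigidity, a unique isometry $\tilde\sigma_0$ of $\tilde X_0$ induces the same automorphism of $G$, and $\tilde\sigma_0^2=1$. Let $G^\sigma$ be the fixed subgroup of this automorphism.

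The fixed point sets of $\tilde\sigma$ and $\tilde\sigma_0$ are non-empty, totally geodesic and contractible. Each covers a component of the fixed point set in the compact quotient. Each has stabilizer $G^\sigma$ in $G$. Indeed, if $\gamma$ stabilizes it, then the commutator of $\gamma$ with the involution is an element of $G$ with fixed points, hence trivial. So $Y$ is homotopy equivalent to $Y_0=G^\sigma\backslash\mathrm{Fix}(\tilde\sigma_0)$. This is a closed real or complex hyperbolic manifold of dimension four.

The real case contradicts Lemma \ref{lem:rigid}. In the complex case $Y$ is orientable, and its signature is non-zero by Hirzebruch proportionality. But for the approximate Einstein metric of $Y$, every point is fixed by an orientation reversing local isometry. Hence the Pontryagin form vanishes, and so does the signature.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pinched}]
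Fix a small $\tau$ as in Proposition \ref{prop:cone}, and let $R\to\infty$. Proposition \ref{prop:bounded} yields Einstein metrics on $X$ and, in dimension four, on $Y$. The metric on $Y$ does not have constant curvature for large $R$, since $u_{1\pm\tau}\neq1$. So Proposition \ref{prop:notsym} gives (3).

We have $|a|\leq C\tau$ for $t=1\pm\tau$. By Proposition \ref{prop:approx}(3),(4), the metric $g$ on $X$ satisfies
\[
|\sec(g)+1|\leq C\tau+o(1),\qquad\int_X|W|^2\,d\vol_g\leq C\tau^2v_0\int_{1/2}^\infty u^{-n}\,du+o(1).
\]
As $v_0$ does not depend on $\tau$, this gives (1) and (2) for small $\tau$ and large $R$.

Finally, $\vol(X,g)\to\infty$ as $R\to\infty$. For $\sec\leq-\frac12$, the simplicial volume is at least $c\vol(X,g)$ \cite{Gro82}. So infinitely many homotopy types occur.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:congruence}]
By Proposition \ref{prop:congruence}, Theorem \ref{thm:all} applies to $X_{N,d}$ and to its slice, for all $d\geq2$. Now use Proposition \ref{prop:notsym}.
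\end{proof}

\begin{rem}
An arbitrarily pinched manifold need not carry a pinched Einstein metric. Farrell and Jones \cite{FJ89} constructed arbitrarily pinched manifolds, for instance in dimension eight, which are homeomorphic but not diffeomorphic to hyperbolic manifolds. By Lemma \ref{lem:rigid} and Mostow rigidity, these have no metric with $\Ric(g)=-7g$ and $|W|\leq c(8)$.
\end{rem}

\end{document}
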